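\documentclass[english]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\ga}{\mathfrak{a}}
\newcommand{\gm}{\mathfrak{m}}
\newcommand{\f}{\mathbf{f}}
\newcommand{\Qpbar}{\overline{\Q}_p}
\newcommand{\rhobar}{\overline{\rho}}
\newcommand{\cyc}{\mathrm{cyc}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diag}{diag}
\newcommand{\smat}[4]{\bigl(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\bigr)}

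\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{ithm}{Theorem}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title{On cyclic $p$-class groups of imaginary quadratic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p$ be an odd prime. The Cohen--Lenstra heuristics predict that every finite abelian $p$-group is the $p$-class group of infinitely many imaginary quadratic fields. We prove this for every non-trivial cyclic $p$-group. In particular, each power of $p$ is the exact power dividing the class number of infinitely many such fields. For sufficiently large $p$, we prove the same for the minus class groups of CM extensions of any totally real field, with prescribed behavior at finitely many primes. The proof applies the trace formula for a definite quaternion algebra to a family of congruent eigenforms.
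\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and motivation}
Cohen and Lenstra proposed in \cite{CL} a conjectural law for the distribution of class groups of imaginary quadratic fields. Fix an odd prime $p$, and write $A_K$ for the Sylow $p$-subgroup of the class group of $K$. They predict that, for any finite abelian $p$-group $A$, the proportion of imaginary quadratic $K$ with $A_K\cong A$ is
$$\frac{1}{\#\Aut(A)}\prod_{i\ge 1}(1-p^{-i}).$$
This number is positive, so the following question should always have an affirmative answer:
\begin{quote}\itshape
Are there infinitely many imaginary quadratic fields $K$ with $A_K\cong A$?
\end{quote}

Earlier work on the question is of two kinds. The first bounds $A_K$ from below. Nagell \cite{Nagell}, and later Ankeny and Chowla \cite{AC}, constructed infinitely many $K$ with an ideal class of any given order, by exhibiting elements whose norm is a perfect power. Yamamoto \cite{Yamamoto} obtained two independent such classes, and Soundararajan \cite{Sound}, among others, counted the fields with one such class. These constructions say nothing about the rest of $A_K$.

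The second kind treats the trivial group. Hartung \cite{Hartung} used a class number relation to find infinitely many $K$ with $A_K=0$, and for $p=3$ a positive proportion is supplied by Davenport and Heilbronn \cite{DH}. Local conditions and quantitative bounds were obtained by Horie \cite{Horie}, Bruinier \cite{Bruinier}, Kohnen and Ono \cite{KO}, Wiles \cite{Wiles} and Beckwith \cite{Beckwith}. For CM extensions of totally real fields, see Naito \cite{Naito} and the recent paper of Ho\`ang \cite{Hoang}.

Much more is known at the prime $2$, where genus theory is available. Dominguez, Miller and Wong \cite{DMW} showed that every cyclic $2$-group occurs infinitely often, and Smith \cite{Smith} determined the distribution of $2A_K$. For odd $p$, as far as we know, the question has not been answered for any non-trivial $A$.

The purpose of this paper is to answer it for every odd $p$ and every cyclic $A$. We do so by constructing a class number relation in which \emph{all} the fields have an ideal class of order $p^e$, and then showing that the value of the relation is not divisible by $p^{e+1}$. The method does not reach non-cyclic groups, and it does not give a positive proportion of fields.

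\subsection{Outline of the paper}
Section~\ref{sec:forms} collects the facts we need about automorphic forms on totally definite quaternion algebras and their Galois representations.

In Section~\ref{sec:traces}, we fix $m=p^e$ and introduce the algebra generated by the Hecke operators whose eigenvalues are the traces of $m$-th powers of Frobenius elements. We compose an element of this algebra with a diamond operator of order $p$ at an auxiliary prime $v$. Each term in the formula for the trace is then a multiple of the minus $p$-class number of a field $K$ containing an element $\xi$ which generates the $m$-th power of an ideal. The diamond operator prevents $\xi$ from being a $p$-th power, so the ideal has order exactly $m$. This is Nagell's mechanism, placed inside the method of Hartung and Horie.

In Section~\ref{sec:families}, we compute the same trace spectrally. The use of Galois representations together with a trace formula to study class numbers is due to Wiles \cite{Wiles}. Our smaller Hecke algebra still separates systems of eigenvalues mod $p$, so we can project to the forms congruent to a single, suitably isolated, eigenform. If $v$ is chosen as in the work of Taylor and Wiles \cite{TW}, these forms make up a family over the group ring of $\Z/p\Z$. The main new step is a congruence (Lemma~\ref{lem:moment}) which expresses a weighted sum of the traces, divided by $pm$, in terms of the first two derivatives of a Hecke eigenvalue along the family. Twisting by inertia at $v$ shows that this expression is not always zero.

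Section~\ref{sec:main} combines the two calculations. Applying the result to an elliptic curve of conductor $37$ gives the following (Corollary~\ref{cor:Q}):

\begin{ithm}\label{ithm:Q}
Let $p$ be an odd prime and $e\ge 1$ an integer. There are infinitely many imaginary quadratic fields $K$ such that $A_K\cong \Z/p^e\Z$.
\end{ithm}

If we exclude finitely many primes $p$, we can also change the base field and impose arbitrary local conditions (Corollary~\ref{cor:F}). Let $A_K^-$ denote the subgroup of $A_K$ on which complex conjugation acts by $-1$.

\begin{ithm}\label{ithm:F}
Let $F$ be a totally real field and $S$ a finite set of primes of $F$. For each $u\in S$, let $K_u$ be a quadratic \'etale $F_u$-algebra. For all but finitely many primes $p$, the following holds for every $e\ge 1$: there are infinitely many CM quadratic extensions $K/F$ such that $A_K^-\cong \Z/p^e\Z$ and $K\otimes_F F_u\cong K_u$ for all $u\in S$.
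\end{ithm}

\subsection{Notation and conventions}
Throughout, $F$ is a totally real field, possibly $\Q$, and $\Gamma_F=\Gal(\overline F/F)$. For a prime $w$ of $F$, we write $\CO_{F,w}$ for the ring of integers of $F_w$, $\varpi_w$ for a uniformizer, $\F_w$ for the residue field and $q_w$ for its order. We let $\Frob_w$ denote an \emph{arithmetic} Frobenius element, and we normalize local class field theory so that it corresponds to a uniformizer.

The letter $p$ denotes an odd prime, and $m=p^e$ with $e\ge 1$. We write $\chi_\cyc$ for the $p$-adic cyclotomic character, and fix an isomorphism $\Qpbar\cong\mathbb{C}$. We let $\CO$ be the ring of integers of a sufficiently large finite extension of $\Q_p$ in $\Qpbar$, with uniformizer $\varpi$ and residue field $k$.

A \emph{CM extension} is a totally imaginary quadratic extension $K/F$. We write $x\mapsto\overline x$ for its non-trivial automorphism. Since $p$ is odd, $A_K=A_K^+\oplus A_K^-$, and $A_K=A_K^-$ if $F=\Q$. We let $W_K$ be the group of elements of $K^\times$ all of whose valuations are divisible by $p$. The quotient $W_K/(K^\times)^p$ is finite.

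\section{Automorphic forms on totally definite quaternion algebras}\label{sec:forms}

\subsection{Spaces of forms}\label{ssec:spaces}
Let $B$ be a totally definite quaternion algebra over $F$ with a maximal order $\CO_B$. We assume that
\begin{equation}\label{eqn:torsion}
\text{$B^\times$ has no element of order $p$.}
\end{equation}
Put $G=B^\times/F^\times$, $G_w=B_w^\times/F_w^\times$ and $G_\f=(B\otimes_F\A_{F,\f})^\times/\A_{F,\f}^\times$, where $\A_{F,\f}$ is the ring of finite adeles. Then $G$ is discrete and cocompact in $G_\f$. If $K\subset B$ is a CM extension, then $\gamma\mapsto\gamma/\overline\gamma$ embeds $K^\times/F^\times$ in $K^\times$. Hence $G$ has no element of order $p$ either.

Let $U_w^\circ$ be the image of $\CO_{B,w}^\times$ in $G_w$, and put $U^\circ=\prod_w U_w^\circ$. When $B$ is split at $w$, we identify $\CO_{B,w}$ with $M_2(\CO_{F,w})$.

For an open compact subgroup $U$ of $G_\f$ and a ring $R$, let $M(U,R)$ be the module of $R$-valued functions on the finite set $Y_U=G\backslash G_\f/U$. A compactly supported bi-$U$-invariant function $f:G_\f\to\Z$ acts on $M(U,R)$ by
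$$(f\varphi)(x)=\sum_{g\in G_\f/U}f(g)\varphi(xg).$$
If $B$ is split at $w$ and $U_w^\circ\subset U$, then the double coset of $\diag(\varpi_w,1)$ defines the Hecke operator $T_w$.

\subsection{Associated Galois representations}\label{ssec:galois}
We recall some consequences of the Jacquet--Langlands correspondence \cite{JL}. The representation $\varinjlim_U M(U,\Qpbar)$ of $G_\f$ is a direct sum of irreducible representations $\pi=\otimes'_w\pi_w$, which we call \emph{automorphic}. Each occurs once, and is determined by its $T_w$-eigenvalues for almost all $w$. If $\pi$ is finite-dimensional, it is the composite of the reduced norm with an idele class character $\eta$ satisfying $\eta^2=1$. Otherwise we call $\pi$ \emph{cuspidal}. In that case it corresponds to a Hilbert newform of parallel weight two and trivial central character, and $\pi_w$ is infinite-dimensional whenever $B$ is split at $w$.

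\begin{theorem}[Eichler--Shimura, Carayol \cite{Carayol1}, Taylor \cite{Taylor1}]\label{thm:galois}
If $\pi$ is cuspidal, then there is a continuous representation $\rho_\pi:\Gamma_F\to\GL_2(\Qpbar)$ with determinant $\chi_\cyc$, such that the following holds for every $w\nmid p$ at which $B$ is split.
\begin{enumerate}
\item If $\pi_w$ is the normalized induction $I(\mu,\mu^{-1})$, then the restriction of $\rho_\pi$ to the Weil group of $F_w$ has finite image on inertia, and its semisimplification is $|\cdot|^{-1/2}\mu\oplus|\cdot|^{-1/2}\mu^{-1}$.
\item If $\pi_w$ is a twist of the Steinberg representation, then the semisimplification of this restriction has the form $\eta\oplus\eta\chi_\cyc$.
\end{enumerate}
In particular, if $\pi_w$ is unramified, then $\rho_\pi$ is unramified at $w$ and $\tr\rho_\pi(\Frob_w)$ is the eigenvalue of $T_w$.
\end{theorem}

For one-dimensional $\pi$, the last assertion holds with $\rho_\pi=\eta\oplus\eta\chi_\cyc$. In either case, we write $\rhobar_\pi$ for the semisimplified reduction of $\rho_\pi$.

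\subsection{Local conditions}\label{ssec:local}
The following data keep track of local conditions. For Theorem~\ref{ithm:Q} we will take $S=\emptyset$, so that $U=U^\circ$ and $h=1$.

\begin{definition}
A \emph{local datum} $(U,h)$ consists of a finite set $S$ of primes and, for each $u\in S$, an open normal subgroup $U_u$ of $U_u^\circ$ and an element $h_u\in U_u^\circ$. We put
$$U=\prod_{u\in S}U_u\times\prod_{w\notin S}U_w^\circ\qquad\text{and}\qquad h=(h_u)_{u\in S}\in U^\circ.$$
A CM extension $K$ is \emph{of type $(U,h)$} if, for each $u\in S$, we have $K\otimes_F F_u\cong F_u[b]$ for some $b\in B_u^\times$ whose image lies in $h_uU_u$.
\end{definition}

If $B$ is split at $w$, let $V_w$ be the representation of $U_w^\circ$ on locally constant $\Qpbar$-valued functions on $\PP^1(F_w)$. Otherwise let $V_w$ be the trivial representation. We define
$$V=\bigotimes_{u\in S}V_u^{U_u}\qquad\text{and}\qquad\lambda=\tr(h\,|\,V).$$
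Since $V$ is a permutation representation, $\lambda$ is a non-negative integer. It equals $1$ if $S=\emptyset$.

\begin{lemma}\label{lem:restriction}
If $\pi$ is cuspidal and $\pi_w$ has a non-zero $U_w^\circ$-fixed vector, then the restriction of $\pi_w$ to $U_w^\circ$ is isomorphic to $V_w$. In particular, the space of such vectors is one-dimensional.
\end{lemma}

\begin{proof}
If $B$ is split at $w$, then $\pi_w$ is an irreducible unramified principal series, and the claim follows from the Iwasawa decomposition. Otherwise $U_w^\circ$ is normal of index two in $G_w$, so $\pi_w$ is a character of $G_w/U_w^\circ$.
\end{proof}

\subsection{Level structure at an auxiliary prime}\label{ssec:aux}
Fix a local datum $(U,h)$. Let $Q_0$ consist of the primes in $S$, the primes over $p$ and the primes at which $B$ ramifies. Let $v\notin Q_0$ be a prime with $q_v\equiv 1\bmod p$, and put
$$\Delta=\F_v^\times/(\F_v^\times)^p,\qquad\Lambda=\CO[\Delta].$$
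Thus $\Delta$ is cyclic of order $p$, and $\Lambda$ is a complete local ring with residue field $k$. We fix a generator $\delta$ of $\Delta$.

Let $U_{0,v}\subset U_v^\circ$ be the image of the group of matrices which are upper-triangular mod $v$. Let $U_{1,v}$ be the kernel of the surjection
$$U_{0,v}\longrightarrow\Delta,\qquad\smat abcd\longmapsto a/d.$$
For $i=0,1$, we write $U_i$ (resp.~$U_i^\circ$) for the group obtained from $U$ (resp.~$U^\circ$) on replacing its factor at $v$ by $U_{i,v}$.

Put $Q=Q_0\cup\{v\}$, and let $\TT$ be the polynomial ring over $\CO$ in the variables $T_w$ for $w\notin Q$. The module $M(U_1,\CO)$ carries commuting actions of $\TT$, of $h$, of $\Delta=U_0/U_1$, and of the operator $T_v$ defined by $U_{1,v}\diag(\varpi_v,1)U_{1,v}$.

\begin{lemma}\label{lem:free}
The $\Lambda$-modules $M(U_1,\CO)$ and $M(U_1^\circ,\CO)$ are free.
\end{lemma}

\begin{proof}
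The stabilizer in $\Delta$ of the point of $Y_{U_1}$ represented by $x$ is a quotient of $G\cap xU_0x^{-1}$. This group is finite, and its order is prime to $p$ by (\ref{eqn:torsion}). Hence $\Delta$ acts freely on $Y_{U_1}$. The same argument applies to $U_1^\circ$.
\end{proof}

We also recall the standard description of $\pi_v^{U_{1,v}}$ in terms of the Jacquet module (compare \cite[\S\S1--2]{Taylor2}). Suppose that $\pi$ is cuspidal and $\pi_v^{U_{1,v}}\ne0$. Then either $\pi_v$ is a twist of the Steinberg representation, or $\pi_v=I(\mu,\mu^{-1})$ where the restriction of $\mu$ to $\CO_{F,v}^\times$ factors through $\Delta$. In the second case $\pi_v^{U_{1,v}}$ is two-dimensional. Its two constituents under $T_v$ and $\Delta$ correspond to the two characters $\psi=|\cdot|^{-1/2}\mu^{\pm1}$, with $T_v$ acting by $\psi(\varpi_v)$ and $\Delta$ by the restriction of $\psi$ to $\CO_{F,v}^\times$.

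\section{Traces and class groups}\label{sec:traces}

We keep the notation of \S\ref{ssec:aux}.

\subsection{A subalgebra of the Hecke algebra}
Let $D_m\in\Z[T,N]$ be the Dickson polynomial, characterized by
$$D_m(x+y,xy)=x^m+y^m.$$
Since $m$ is a power of $p$, we have $D_m(T,N)\equiv T^m\bmod p$. For $w\notin Q$, define
$$\Psi_w=D_m(T_w,q_w),$$
and let $\TT^{(m)}$ be the $\CO$-subalgebra of $\TT$ generated by the $\Psi_w$.

\begin{lemma}\label{lem:idempotent}
Let $\gm$ be a maximal ideal of $\TT$ containing $\varpi$. The projection of $M(U_1,\CO)$ onto its direct summand $M(U_1,\CO)_\gm$ is given by an element of $\TT^{(m)}$.
\end{lemma}

\begin{proof}
Let $R'\subset R$ be the images of $\TT^{(m)}\subset\TT$ in $\End_\CO(M(U_1,\CO))$. These are finite $\CO$-algebras, and the projection is an idempotent $\varepsilon\in R$. Since $\Psi_w\equiv T_w^m\bmod p$, the $m$-th power of any element of $R$ lies in $R'+pR$. Therefore $\varepsilon=\varepsilon^m$ is congruent mod $pR$ to some $y\in R'$. The sequence $y^{p^i}$ converges to $\varepsilon$, and $R'$ is closed in $R$.
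\end{proof}

\subsection{The trace formula}
Let $\CK_v$ be the set of CM extensions $K$ of type $(U,h)$ such that
\begin{enumerate}
\item[(a)] $A_K^-$ contains an element of order $m$;
\item[(b)] some element of $W_K$ is not a $p$-th power in the completion of $K$ at some prime over $v$.
\end{enumerate}

\begin{proposition}\label{prop:trace}
Suppose that $T\in\TT^{(m)}$ and that $j$ is not divisible by $p$. Then
$$\tr\bigl(Th\delta^j\,|\,M(U_1,\CO)\bigr)\ \in\ \sum_{K\in\CK_v}p\cdot\#A_K^-\cdot\CO.$$
\end{proposition}

\begin{proof}
By linearity we may assume that $T$ is a monomial in the $\Psi_w$. The operator $Th\delta^j$ is then given by an integer-valued function $f=\prod_w f_w$, where
\begin{itemize}
\item $f_w$ is a power of $\Psi_w$ in the spherical Hecke algebra if $w\notin Q$;
\item $f_u$ is the characteristic function of $h_uU_u$ if $u\in S$;
\item $f_v$ is the characteristic function of the preimage of $\delta^j$ in $U_{0,v}$;
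\item $f_w$ is the characteristic function of $U_w^\circ$ for the remaining $w\in Q$.
\end{itemize}
Normalize the Haar measure on each $G_w$ so that the corresponding factor of $U_1$ has volume one. The trace is then
\begin{equation}\label{eqn:kernel}
\int_{G\backslash G_\f}\ \sum_{\gamma\in G}f(x^{-1}\gamma x)\,dx,
\end{equation}
and only finitely many conjugacy classes in $G$ contribute.

Consider such a class, and represent it by $\gamma\in B^\times$. At $v$, a scalar multiple of $\gamma$ is conjugate to a matrix $\smat abcd\in\GL_2(\CO_{F,v})$ such that $v\mid c$ and $a/d$ is not a $p$-th power mod $v$. In particular $a\not\equiv d\bmod v$. Therefore $K=F(\gamma)$ is a CM extension in which $v$ splits, and
$$\xi=\gamma/\overline\gamma$$
is congruent to $(a/d)^{\pm1}$ at the primes over $v$. So $\xi$ is not a $p$-th power at those primes. The choice of the $f_u$ ensures that $K$ is of type $(U,h)$.

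Since $\xi\ne-1$, the centralizer of $\gamma$ in $G$ is $Z=K^\times/F^\times$. Define $Z_w$ and $Z_\f$ in the same way as $G_w$ and $G_\f$. Let $Z_w^\circ$ be the maximal compact subgroup of $Z_w$, give it volume one, and put $Z^\circ=\prod_w Z_w^\circ$. The contribution of the class of $\gamma$ to (\ref{eqn:kernel}) is
\begin{equation}\label{eqn:term}
\vol(Z\backslash Z_\f)\prod_w I_w,\qquad\text{where}\quad I_w=\int_{Z_w\backslash G_w}f_w(x^{-1}\gamma x)\,dx.
\end{equation}

We first show that (\ref{eqn:term}) lies in $p\cdot\#A_K^-\cdot\Z_{(p)}$. We have
$$\vol(Z\backslash Z_\f)=\frac{\#(Z\backslash Z_\f/Z^\circ)}{\#(Z\cap Z^\circ)}.$$
The denominator is the order of a finite subgroup of $G$, so it is prime to $p$. The group $Z\backslash Z_\f/Z^\circ$ is the quotient of the class group of $K$ by the classes of conjugation-invariant ideals. Its $p$-part is therefore $A_K/A_K^+\cong A_K^-$.

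Next, suppose that $C\subset G_w$ is an open compact subgroup and that $f_w$ is invariant under conjugation by $C$. Then
$$I_w=\vol(C)\sum_{x\in Z_w\backslash G_w/C}f_w(x^{-1}\gamma x)\,[Z_w^\circ:Z_w\cap xCx^{-1}].$$
For $w\ne v$, we take $C$ to be the factor of $U_1$ at $w$. This shows that $I_w$ is an integer, equal to $1$ for almost all $w$. For $w=v$, we may take $C=U_{0,v}$, which has volume $p$. Thus $I_v\in p\Z$, and the claim follows.

It remains to show that $K\in\CK_v$ if (\ref{eqn:term}) is non-zero. We claim that in this case every valuation of $\xi$ is divisible by $m$. If $w$ does not split in $K$, then $\xi$ is a unit at the prime over $w$, because $\xi\overline\xi=1$. If $w\in Q$, then $\gamma$ lies in a compact subgroup of $G_w$, so again $\xi$ is a unit at the primes over $w$.

Suppose then that $w\notin Q$ splits in $K$. In $G_w$, the element $\gamma$ is conjugate to $\diag(z,1)$, where $z\ne1$ is the image of $\xi$ at a prime over $w$. Write $\sum_i s_iX^i$ for the Satake transform of $f_w$. The descent formula for split orbital integrals (see \cite[\S4.2]{Cartier}) reads
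$$I_w=|z|^{1/2}\,|1-z|^{-1}\,s_{\ord_w(z)}.$$
The Satake transform of $T_w$ is $q_w^{1/2}(X+X^{-1})$, so that of $\Psi_w$ is $q_w^{m/2}(X^m+X^{-m})$. Hence $s_i=0$ unless $m\mid i$. As $I_w\ne0$, the claim follows.

In particular $\xi\in W_K$, which gives (b). Moreover $(\xi)=\ga^m$ for a fractional ideal $\ga$ with $\ga\overline\ga=(1)$, so the class of $\ga$ lies in $A_K^-$. Suppose that its order is less than $m$. Then $\xi=\eta y^p$ for some unit $\eta$ and some $y\in K^\times$, and hence
$$\xi^2=\xi/\overline\xi=(\eta/\overline\eta)\,(y/\overline y)^p.$$
Now $\eta/\overline\eta$ is a root of unity in $K\subset B$, so its order is prime to $p$ by (\ref{eqn:torsion}). It follows that $\xi$ is a $p$-th power in $K$, which is a contradiction. This proves (a).
\end{proof}

\section{Families of congruent eigenforms}\label{sec:families}

\subsection{Isolated representations}
Our input on the automorphic side is the following.

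\begin{definition}\label{def:isolated}
Let $(U,h)$ be a local datum. A cuspidal automorphic representation $\pi_0$ is \emph{isolated at level $U$} if
\begin{enumerate}
\item $\pi_0^{U^\circ}\ne0$;
\item the image of $\rhobar_{\pi_0}$ contains a conjugate of $\SL_2(\F_p)$ if $p\ge5$, or of $\GL_2(\F_3)$ if $p=3$;
\item $\pi_0$ is the only automorphic representation $\pi$ with $\pi^U\ne0$ and $\rhobar_\pi\cong\rhobar_{\pi_0}$.
\end{enumerate}
\end{definition}

For the rest of this section we fix such a $\pi_0$, and write $\rhobar=\rhobar_{\pi_0}$. We let $v$ be as in \S\ref{ssec:aux}, and we assume in addition that
\begin{equation}\label{eqn:TW}
\text{$\rhobar(\Frob_v)$ has distinct eigenvalues $\alpha$ and $\beta$.}
\end{equation}
We take $\CO$ large enough that $\alpha,\beta\in k$, that $\CO$ contains the $p$-th roots of unity, and that $\rho_\pi$ is defined over $\CO$ for each of the finitely many $\pi$ with $\pi^{U_1}\ne0$.

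Let $\gm$ be the kernel of the homomorphism $\TT\to k$ sending $T_w$ to $\tr\rhobar(\Frob_w)$. Let $\Pi$ be the set of automorphic representations $\pi$ such that $\pi^{U_1}\ne0$ and $\rhobar_\pi\cong\rhobar$. These are all cuspidal, since $\rhobar$ is irreducible, and
\begin{equation}\label{eqn:decomp}
M(U_1,\CO)_\gm\otimes_\CO\Qpbar=\bigoplus_{\pi\in\Pi}\pi^{U_1}.
\end{equation}

\subsection{The family over $\Lambda$}
Suppose that $\pi\in\Pi$. Since $q_v\equiv1\bmod p$, it follows from (\ref{eqn:TW}) and Theorem~\ref{thm:galois} that $\pi_v$ is not a twist of the Steinberg representation. It is therefore a principal series. The two characters in Theorem~\ref{thm:galois}(1) take distinct values on a Frobenius element, and inertia acts through a finite quotient. Hence the restriction of $\rho_\pi$ to the Weil group at $v$ is their direct sum.

We label the two characters $\psi_{\pi,\alpha}$ and $\psi_{\pi,\beta}$ according to the reductions of their values on $\varpi_v$. Let $\chi_\pi$ be the character of $\Delta$ obtained by restricting $\psi_{\pi,\alpha}$ to $\CO_{F,v}^\times$. By \S\ref{ssec:aux}, the space $\pi_v^{U_{1,v}}$ is the sum of two lines. On the first, $\Delta$ acts by $\chi_\pi$ and $T_v$ by a lift of $\alpha$. On the second, $\Delta$ acts by $\chi_\pi^{-1}$ and $T_v$ by a lift of $\beta$.

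The next proposition is the construction of \cite{TW} for a single auxiliary prime, in the quaternionic form of \cite{Taylor2}.

\begin{proposition}\label{prop:family}
\begin{enumerate}
\item The map $\pi\mapsto\chi_\pi$ is a bijection from $\Pi$ to the set of characters of $\Delta$.
\item For each $\pi\in\Pi$, we have $\pi^{U_1}\cong V\otimes(\chi_\pi\oplus\chi_\pi^{-1})$, compatibly with the actions of $h$ and $\Delta$.
\item There is a continuous lift $\rho:\Gamma_F\to\GL_2(\Lambda)$ of $\rhobar$, unramified outside $Q$ and with determinant $\chi_\cyc$, such that $\chi_\pi\circ\rho\cong\rho_\pi$ for all $\pi\in\Pi$.
\item In a suitable basis, $\rho(\tau)=\diag(\delta,\delta^{-1})$ for some $\tau\in\Gamma_F$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $L$ be the direct summand of $M(U_1,\CO)_\gm$ on which $T_v-\widetilde\alpha$ is topologically nilpotent, where $\widetilde\alpha\in\CO$ lifts $\alpha$. Define $L^\circ\subset M(U_1^\circ,\CO)_\gm$ in the same way. Since $\Lambda$ is local, Lemma~\ref{lem:free} shows that $L$ and $L^\circ$ are free over $\Lambda$.

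For $\pi\in\Pi$, let $d(\pi)$ (resp.~$d^\circ(\pi)$) be the dimension of the subspace of $\otimes'_{w\ne v}\pi_w$ fixed by the prime-to-$v$ part of $U$ (resp.~$U^\circ$). Each character $\chi$ of $\Delta$ occurs once in $\Lambda\otimes_\CO\Qpbar$. Therefore the sums
$$\sum_{\chi_\pi=\chi}d(\pi)\qquad\text{and}\qquad\sum_{\chi_\pi=\chi}d^\circ(\pi)$$
are the ranks of $L$ and $L^\circ$, and in particular they do not depend on $\chi$. If $\chi_\pi$ is trivial, then $\pi_v$ is unramified, so $\pi=\pi_0$ by Definition~\ref{def:isolated}(3). Taking $\chi=1$ and using Lemma~\ref{lem:restriction}, we find that the two ranks are $\dim V$ and $1$.

Thus for each $\chi$ there is exactly one $\pi$ with $\chi_\pi=\chi$ and $d^\circ(\pi)\ne0$. By Lemma~\ref{lem:restriction}, this $\pi$ satisfies (2). In particular $d(\pi)=\dim V$, so no other representation contributes to the first sum. This proves (1) and (2).

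Since $L^\circ$ is free of rank one, $\TT$ acts on it through a homomorphism $\theta:\TT\to\Lambda$. We have $\chi_\pi(\theta(T_w))=\tr\rho_\pi(\Frob_w)$ for $w\notin Q$. Embed $\Lambda$ in $\prod_{\pi\in\Pi}\CO$ by means of the characters $\chi_\pi$. The Chebotarev Density Theorem shows that the trace of $\prod_\pi\rho_\pi$ takes values in $\Lambda$. By a theorem of Carayol \cite[Th\'eor\`eme~2]{Carayol2}, a residually absolutely irreducible representation over $\prod_\pi\CO$ is defined over any closed local $\CO$-subalgebra containing its traces. This gives (3).

Finally, let $\phi$ be a Frobenius element in the Weil group at $v$. By (\ref{eqn:TW}) and Hensel's Lemma, there is a basis in which $\rho(\phi)$ is diagonal, with first entry lifting $\alpha$. In this basis, each $\chi_\pi\circ\rho$ restricts to $\diag(\psi_{\pi,\alpha},\psi_{\pi,\beta})$ on the Weil group. So (4) holds for any element $\tau$ of the inertia group whose image in $\Delta$ is $\delta$.
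\end{proof}

\begin{corollary}\label{cor:spectral}
Suppose that $w\notin Q$, and write
$$D_m\bigl(\tr\rho(\Frob_w),q_w\bigr)=\sum_{j\in\Z/p\Z}c_j\delta^j\qquad(c_j\in\CO).$$
Then $\tr\bigl(\Psi_wh\delta^j\,|\,M(U_1,\CO)_\gm\bigr)=p\lambda(c_j+c_{-j})$ for all $j$.
\end{corollary}

\begin{proof}
By (\ref{eqn:decomp}) and Proposition~\ref{prop:family}, the trace is
$$\lambda\sum_\chi\bigl(\chi(\delta)^j+\chi(\delta)^{-j}\bigr)\sum_i c_i\chi(\delta)^i,$$
where $\chi$ runs over the characters of $\Delta$. Now apply orthogonality.
\end{proof}

\subsection{A congruence for second moments}
For $t=\sum_j t_j\delta^j\in\Lambda$, we define its \emph{moments} to be the elements of $k$ given by
$$t^{[0]}=\sum_j\overline{t_j},\qquad t^{[1]}=\sum_j j\,\overline{t_j},\qquad t^{[2]}=\sum_j j^2\,\overline{t_j}.$$
Here $j$ runs over $\Z/p\Z$, and the bar denotes reduction mod $\varpi$. Note that $t\mapsto t^{[0]}$ is the map from $\Lambda$ to its residue field. For $n\in\CO$, put
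$$r(t,n)=(t^{[0]})^2-4\overline n\qquad\text{and}\qquad\kappa(t,n)=r(t,n)\,t^{[2]}-t^{[0]}(t^{[1]})^2.$$
Both depend only on $t$ and $n$ modulo $\varpi$.

\begin{lemma}\label{lem:moment}
Let $t\in\Lambda$ and $n\in\CO$, and write $D_m(t,n)=\sum_j c_j\delta^j$. Then $c_j\in m\CO$ for $j\ne0$, and the image of $\sum_{j=1}^{p-1}j^2c_j/m$ in $k$ is
$$r(t,n)^{(m-3)/2}\,\kappa(t,n).$$
\end{lemma}

\begin{proof}
We have $\partial D_m/\partial T=mE$, where $E\in\Z[T,N]$ is characterized by $E(x+y,xy)=(x^m-y^m)/(x-y)$. As $m$ is a power of $p$, this quotient is congruent mod $p$ to $(x-y)^{m-1}$. Writing $E'=\partial E/\partial T$, we deduce that
\begin{equation}\label{eqn:E}
E\equiv(T^2-4N)^{(m-1)/2},\qquad E'\equiv-T(T^2-4N)^{(m-3)/2}\pmod p.
\end{equation}

Choose $P\in\CO[X]$ with $P(\delta)=t$, and write $D_m(P,n)=\sum_i C_iX^i$. Thus $c_j$ is the sum of the $C_i$ with $i\equiv j\bmod p$. Applying the derivation $\vartheta=X\,d/dX$ gives
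\begin{equation}\label{eqn:first}
\sum_i iC_iX^i=m\,E(P,n)\,\vartheta P.
\end{equation}
Hence $iC_i\in m\CO$ for all $i$. If $p\nmid i$, it follows that $C_i\in m\CO$, which proves the first assertion. If $p\mid i$, it follows that $i^2C_i\in pm\CO$. Therefore
$$\sum_{j=1}^{p-1}j^2c_j\equiv\sum_i i^2C_i\pmod{pm\CO}.$$
Now apply $\vartheta$ to (\ref{eqn:first}) and set $X=1$, to obtain
$$\frac1m\sum_i i^2C_i=\Bigl(E(P,n)\,\vartheta^2P+E'(P,n)\,(\vartheta P)^2\Bigr)\Big|_{X=1}.$$
The values of $P$, $\vartheta P$ and $\vartheta^2P$ at $X=1$ reduce to $t^{[0]}$, $t^{[1]}$ and $t^{[2]}$. The second assertion now follows from (\ref{eqn:E}).
\end{proof}

\subsection{Non-vanishing}
We know nothing explicit about the moments of $\tr\rho(\sigma)$ for a given $\sigma$. We do however know how they change when $\sigma$ is multiplied by a power of $\tau$, and this is enough.

\begin{proposition}\label{prop:nonvanishing}
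There is a prime $w\notin Q$ such that, for $t=\tr\rho(\Frob_w)$, we have $r(t,q_w)\ne0$ and $\kappa(t,q_w)\ne0$.
\end{proposition}

\begin{proof}
We first find $\sigma\in\Gamma_F$ such that $\rhobar(\sigma)$ has non-zero trace and distinct eigenvalues, and stabilizes neither of two given lines in $\overline k^{\,2}$. Choose coordinates in which the image of $\rhobar$ contains the group in Definition~\ref{def:isolated}(2). If $p\ge5$, let $g\in\SL_2(\F_p)$ be an element of order $p+1$. If $p=3$, let $g\in\GL_2(\F_3)$ be an element of order $8$. In both cases $g$ has non-zero trace, and its eigenlines are a conjugate pair of points of $\PP^1(\F_{p^2})-\PP^1(\F_p)$. There are $p(p-1)/2\ge3$ such pairs. They are disjoint, and $\SL_2(\F_p)$ permutes them transitively. So some conjugate of $g$ has the required properties.

We now use the basis in Proposition~\ref{prop:family}(4), and take the two lines to be those spanned by the reductions of the basis vectors. Write
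$$\rho(\sigma)=\begin{pmatrix}a&b\\c&d\end{pmatrix},\qquad n=\chi_\cyc(\sigma),\qquad s=a^{[0]}+d^{[0]}.$$
By the choice of $\sigma$, the elements $s$, $s^2-4\overline n$ and $b^{[0]}c^{[0]}$ of $k$ are non-zero.

For $i\in\Z$, the matrix $\rho(\sigma\tau^i)$ has determinant $n$ and trace $x_i=a\delta^i+d\delta^{-i}$. The moments of $x_i$ are
\begin{align*}
x_i^{[0]}&=s,\\
x_i^{[1]}&=a^{[1]}+d^{[1]}+i\,(a^{[0]}-d^{[0]}),\\
x_i^{[2]}&=a^{[2]}+d^{[2]}+2i\,(a^{[1]}-d^{[1]})+i^2s.
\end{align*}
Thus $r(x_i,n)=s^2-4\overline n\ne0$ for all $i$. Moreover $\kappa(x_i,n)$ is a polynomial in $i$ of degree at most two, in which the coefficient of $i^2$ is
$$s\bigl(s^2-4\overline n-(a^{[0]}-d^{[0]})^2\bigr)=4s\,b^{[0]}c^{[0]}\ne0.$$
Since $p\ge3$, it follows that $\kappa(x_i,n)\ne0$ for some $i\in\{0,1,2\}$.

By the Chebotarev Density Theorem, there is a prime $w\notin Q$ such that $\rho(\Frob_w)$ and $\rho(\sigma\tau^i)$ have conjugate images in the finite group $\GL_2(\Lambda/\varpi\Lambda)$. This prime has the required properties.
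\end{proof}

\section{Cyclic class groups}\label{sec:main}

\subsection{The general criterion}
We can now compare the two calculations of the trace.

\begin{theorem}\label{thm:main}
Let $p$ be an odd prime, and let $B$ be a totally definite quaternion algebra over $F$ satisfying {\rm(\ref{eqn:torsion})}. Let $(U,h)$ be a local datum for which $\lambda$ is prime to $p$. Suppose that some cuspidal automorphic representation $\pi_0$ is isolated at level $U$. Then for every $e\ge1$, there are infinitely many CM extensions $K/F$ of type $(U,h)$ such that $A_K^-\cong\Z/p^e\Z$.
\end{theorem}

\begin{proof}
Let $K_1,\ldots,K_\ell$ be any finite list of CM extensions. We will construct a field $K$ as in the statement which is not on the list.

Let $H_0=F(\mu_p)K_1\cdots K_\ell$, and let $H$ be obtained from $H_0$ by adjoining the $p$-th roots of all elements of the groups $W_{K_i}$. Then $H/F$ is a finite Galois extension, and both $H/H_0$ and $H_0/F$ are abelian. Hence $\rhobar(\Gal(\overline F/H))$ contains the second derived subgroup of $\rhobar(\Gamma_F)$, where $\rhobar=\rhobar_{\pi_0}$.

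The second derived subgroup of $\SL_2(\F_p)$ is $\SL_2(\F_p)$ if $p\ge5$, and that of $\GL_2(\F_3)$ is the quaternion group of order $8$. Each of these contains an element with eigenvalues $\pm\sqrt{-1}$. By the Chebotarev Density Theorem, there is therefore a prime $v\notin Q_0$ which splits completely in $H$ and satisfies (\ref{eqn:TW}). Since $\mu_p\subset H$, we have $q_v\equiv1\bmod p$. Moreover every element of $W_{K_i}$ is a $p$-th power at every prime over $v$, so none of the $K_i$ belongs to $\CK_v$.

For each $K\in\CK_v$, the group $A_K^-$ contains an element of order $m=p^e$. It therefore suffices to show that $\#A_K^-=m$ for some $K\in\CK_v$. Suppose on the contrary that $pm$ divides $\#A_K^-$ for all $K\in\CK_v$.

Choose $w$ as in Proposition~\ref{prop:nonvanishing}, and define the $c_j$ as in Corollary~\ref{cor:spectral}. By Lemma~\ref{lem:idempotent}, there is an element $\varepsilon\in\TT^{(m)}$ acting on $M(U_1,\CO)$ as the projection onto $M(U_1,\CO)_\gm$. We apply Proposition~\ref{prop:trace} with $T=\varepsilon\Psi_w$. Together with Corollary~\ref{cor:spectral}, it gives
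$$p\lambda(c_j+c_{-j})\in p^2m\CO\qquad\text{for }j=1,\ldots,p-1.$$
Since $\lambda$ is a unit, we deduce that
$$2\sum_{j=1}^{p-1}j^2\,\frac{c_j}{m}\equiv\sum_{j=1}^{p-1}j^2\,\frac{c_j+c_{-j}}{m}\equiv0\pmod\varpi.$$
On the other hand, Lemma~\ref{lem:moment} and the choice of $w$ show that the left side is a unit. This contradiction completes the proof.
\end{proof}

\begin{remark}
The hypotheses of the theorem do not involve $e$. The same prime $v$, family $\rho$ and prime $w$ serve for all $e\ge1$, since $e$ enters the formula of Lemma~\ref{lem:moment} only through the exponent of a unit.
\end{remark}

\subsection{Imaginary quadratic fields}
When $F=\Q$, one eigenform satisfies the hypotheses for all odd $p$.

\begin{corollary}\label{cor:Q}
For every odd prime $p$ and every $e\ge1$, there are infinitely many imaginary quadratic fields $K$ with $A_K\cong\Z/p^e\Z$.
\end{corollary}

\begin{proof}
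Let $B$ be the quaternion algebra over $\Q$ ramified at $37$ and $\infty$. Take $S=\emptyset$, so that $U=U^\circ$ and $\lambda=1$. If $p\ge5$, then $[\Q(\mu_p):\Q]>2$. If $p=3$, then $37$ splits in $\Q(\mu_p)$. In either case $\Q(\mu_p)$ does not embed in $B$, so (\ref{eqn:torsion}) holds.

By the Jacquet--Langlands correspondence, the automorphic representations $\pi$ with $\pi^{U^\circ}\ne0$ are the trivial representation and those attached to newforms in $S_2(\Gamma_0(37))$. There are two such newforms (see \cite{Cremona}), with $T_2$-eigenvalues $-2$ and $0$. Let $\pi_0$ correspond to the first, which is attached to the elliptic curve
$$y^2+y=x^3-x.$$
Serre showed \cite[5.5.6]{Serre} that the Galois representation on the $p$-torsion of this curve has image $\GL_2(\F_p)$ for every $p$. In particular, $\rhobar_{\pi_0}$ is not isomorphic to the reducible representation attached to the trivial $\pi$. Since $-2\not\equiv0\bmod p$, it is not isomorphic to the one attached to the second newform either. Thus $\pi_0$ is isolated at level $U^\circ$, and Theorem~\ref{thm:main} applies.
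\end{proof}

\subsection{CM extensions with local conditions}
For general $F$ we use the following result of Ribet \cite{Ribet} (for $F=\Q$) and Dimitrov \cite[Prop.~0.1]{Dimitrov}. If a Hilbert newform of parallel weight two is not of CM type, then for all but finitely many $p$, the image of each of its mod $p$ Galois representations contains a conjugate of $\SL_2(\F_p)$.

\begin{corollary}\label{cor:F}
Let $F$, $S$ and $(K_u)_{u\in S}$ be as in Theorem~\ref{ithm:F}. For all but finitely many $p$, and for all $e\ge1$, there are infinitely many CM extensions $K/F$ such that $A_K^-\cong\Z/p^e\Z$ and $K\otimes_F F_u\cong K_u$ for all $u\in S$.
\end{corollary}

\begin{proof}
We choose $B$, $(U,h)$ and $\pi_0$ independently of $p$, working with complex coefficients.

Let $B$ be totally definite, and ramified at a prime $u\in S$ exactly when $K_u$ is a field. Outside $S$, let it ramify at one or two primes of large norm, the number being determined by parity. By Eichler's mass formula, $\#Y_{U^\circ}$ tends to infinity with these norms. The number of one-dimensional $\pi$ with $\pi^{U^\circ}\ne0$ is at most the narrow class number of $F$. We may therefore assume that there is a cuspidal $\pi_0$ with $\pi_0^{U^\circ}\ne0$. The local components of the corresponding Hilbert newform at the primes where $B$ ramifies are twists of the Steinberg representation, so the newform is not of CM type.

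For $u\in S$, choose an embedding $K_u\hookrightarrow B_u$ carrying the maximal order of $K_u$ into $\CO_{B,u}$. Let $h_u\in U_u^\circ$ be the image of a unit of this order which does not lie in $F_u$. The algebra generated by a regular semisimple element of $B_u$ is determined by the square class of its discriminant, which is locally constant. So we can choose the open normal subgroups $U_u$ so small that every $K$ of type $(U,h)$ satisfies $K\otimes_F F_u\cong K_u$ for all $u\in S$.

If $B$ is split at $u\in S$, then $K_u\cong F_u\times F_u$, so $h_u$ has a fixed point in $\PP^1(F_u)$. Its trace on $V_u^{U_u}$ is the number of its fixed points in $U_u\backslash\PP^1(F_u)$, and is therefore positive. Hence $\lambda>0$.

Now let $p$ vary. For all but finitely many $p$, we have $p\nmid\lambda$ and $[F(\mu_p):F]>2$, and the latter implies (\ref{eqn:torsion}). Condition (2) of Definition~\ref{def:isolated} holds for all but finitely many $p$ by the result recalled above. Finally, there are only finitely many $\pi\ne\pi_0$ with $\pi^U\ne0$. For each of them, some $T_w$ has different eigenvalues on $\pi$ and $\pi_0$. These eigenvalues are algebraic integers, so they are congruent at only finitely many primes. Thus $\pi_0$ is isolated at level $U$ for all but finitely many $p$, and Theorem~\ref{thm:main} gives the result.
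\end{proof}

\begin{remark}
If $p$ does not divide the class number of $F$, then $A_K=A_K^-$. So for all large $p$, the corollary prescribes the whole $p$-class group of $K$.
\end{remark}

\begin{remark}
The restriction to cyclic groups comes from Proposition~\ref{prop:trace}. Each conjugacy class in $G$ provides a single element $\xi$, and hence a single ideal class of known order. The question in the introduction remains open for non-cyclic $A$.
\end{remark}

\begin{thebibliography}{DMW13}

\bibitem[AC55]{AC} N.~C. Ankeny and S.~Chowla, \emph{On the divisibility of the class number of quadratic fields}, Pacific J. Math. \textbf{5} (1955), 321--324.

\bibitem[Bec17]{Beckwith} O.~Beckwith, \emph{Indivisibility of class numbers of imaginary quadratic fields}, Res. Math. Sci. \textbf{4} (2017), Paper No.~20.

\bibitem[Bru99]{Bruinier} J.~H. Bruinier, \emph{Nonvanishing modulo $\ell$ of Fourier coefficients of half-integral weight modular forms}, Duke Math. J. \textbf{98} (1999), 595--611.

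\bibitem[Car86]{Carayol1} H.~Carayol, \emph{Sur les repr\'esentations $\ell$-adiques associ\'ees aux formes modulaires de Hilbert}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{19} (1986), 409--468.

\bibitem[Car94]{Carayol2} H.~Carayol, \emph{Formes modulaires et repr\'esentations galoisiennes \`a valeurs dans un anneau local complet}, Contemp. Math. \textbf{165}, Amer. Math. Soc., 1994, 213--237.

\bibitem[Crt79]{Cartier} P.~Cartier, \emph{Representations of $p$-adic groups: a survey}, Proc. Sympos. Pure Math. \textbf{33}, Part~1, Amer. Math. Soc., 1979, 111--155.

\bibitem[CL84]{CL} H.~Cohen and H.~W. Lenstra, Jr., \emph{Heuristics on class groups of number fields}, Lecture Notes in Math. \textbf{1068}, Springer, 1984, 33--62.

\bibitem[Cre97]{Cremona} J.~E. Cremona, \emph{Algorithms for modular elliptic curves}, 2nd ed., Cambridge University Press, 1997.

\bibitem[DH71]{DH} H.~Davenport and H.~Heilbronn, \emph{On the density of discriminants of cubic fields. II}, Proc. Roy. Soc. London Ser. A \textbf{322} (1971), 405--420.

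\bibitem[Dim05]{Dimitrov} M.~Dimitrov, \emph{Galois representations modulo $p$ and cohomology of Hilbert modular varieties}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{38} (2005), 505--551.

\bibitem[DMW13]{DMW} C.~Dominguez, S.~J. Miller and S.~Wong, \emph{Quadratic fields with cyclic $2$-class groups}, J. Number Theory \textbf{133} (2013), 926--939.

\bibitem[Har74]{Hartung} P.~Hartung, \emph{Proof of the existence of infinitely many imaginary quadratic fields whose class number is not divisible by $3$}, J. Number Theory \textbf{6} (1974), 276--278.

\bibitem[Hoa26]{Hoang} T.~Ho\`ang, \emph{Relative class numbers of CM extensions: Valuation bounds and indivisibility}, preprint, arXiv:2611.36495, 2026.

\bibitem[Hor90]{Horie} K.~Horie, \emph{Trace formulae and imaginary quadratic fields}, Math. Ann. \textbf{288} (1990), 605--612.

\bibitem[JL70]{JL} H.~Jacquet and R.~P. Langlands, \emph{Automorphic forms on $\GL(2)$}, Lecture Notes in Math. \textbf{114}, Springer, 1970.

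\bibitem[KO99]{KO} W.~Kohnen and K.~Ono, \emph{Indivisibility of class numbers of imaginary quadratic fields and orders of Tate--Shafarevich groups of elliptic curves with complex multiplication}, Invent. Math. \textbf{135} (1999), 387--398.

\bibitem[Nag22]{Nagell} T.~Nagell, \emph{\"Uber die Klassenzahl imagin\"ar-quadratischer Zahlk\"orper}, Abh. Math. Sem. Univ. Hamburg \textbf{1} (1922), 140--150.

\bibitem[Nai91]{Naito} H.~Naito, \emph{Indivisibility of class numbers of totally imaginary quadratic extensions and their Iwasawa invariants}, J. Math. Soc. Japan \textbf{43} (1991), 185--194.

\bibitem[Rib85]{Ribet} K.~A. Ribet, \emph{On $l$-adic representations attached to modular forms. II}, Glasgow Math. J. \textbf{27} (1985), 185--194.

\bibitem[Ser72]{Serre} J.-P. Serre, \emph{Propri\'et\'es galoisiennes des points d'ordre fini des courbes elliptiques}, Invent. Math. \textbf{15} (1972), 259--331.

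\bibitem[Smi17]{Smith} A.~Smith, \emph{$2^\infty$-Selmer groups, $2^\infty$-class groups, and Goldfeld's conjecture}, preprint, arXiv:1702.02325, 2017.

\bibitem[Sou00]{Sound} K.~Soundararajan, \emph{Divisibility of class numbers of imaginary quadratic fields}, J. London Math. Soc. (2) \textbf{61} (2000), 681--690.

\bibitem[Tay89]{Taylor1} R.~Taylor, \emph{On Galois representations associated to Hilbert modular forms}, Invent. Math. \textbf{98} (1989), 265--280.

\bibitem[Tay06]{Taylor2} R.~Taylor, \emph{On the meromorphic continuation of degree two $L$-functions}, Doc. Math., Extra Vol. (2006), 729--779.

\bibitem[TW95]{TW} R.~Taylor and A.~Wiles, \emph{Ring-theoretic properties of certain Hecke algebras}, Ann. of Math. (2) \textbf{141} (1995), 553--572.

\bibitem[Wil15]{Wiles} A.~Wiles, \emph{On class groups of imaginary quadratic fields}, J. London Math. Soc. (2) \textbf{92} (2015), 411--426.

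\bibitem[Yam70]{Yamamoto} Y.~Yamamoto, \emph{On unramified Galois extensions of quadratic number fields}, Osaka J. Math. \textbf{7} (1970), 57--76.

\end{thebibliography}

\end{document}
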